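\documentclass[twoside,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
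\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tq}{\mathsf{t}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Motivic theta lifts]{Motivic theta lifts and Beilinson regulators on Shimura varieties of orthogonal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Shimura variety of type $SO(2r,2)$ over a totally real field of degree $d$. We construct a theta lift with values in $CH^{r+1}(X,1)$. Its input is an algebraic linear form on the first coherent cohomology of a Hilbert--Siegel variety of genus $r+1$. Its output is made of functions with special divisors on special cycles, and its regulator at each real place is a classical theta lift. Under mild hypotheses on an automorphic representation $\pi$, these regulators span the $\pi$-part of Deligne cohomology. If $\pi$ has generic parameter and contributes at every real place, they give a $\Qb$-structure of the rank $d$ predicted by Beilinson, and the regulator matrix is a period matrix of the Hilbert--Siegel variety.
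\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Background and main results}
Let $F$ be a totally real field of degree $d$. Let $V$ be an anisotropic quadratic space over $F$, of signature $(2r,2)$ at one real place and positive definite at the others, with $r\geq 1$. Put $m=r+1$ and $H=SO(V)$. A neat open compact subgroup $K\subset H(\A_f)$ determines a smooth projective Shimura variety $X=X_K$ over $F$ of dimension $2r$.

A class in $CH^m(X,1)$ is represented by a sum $\xi=\sum_j(Y_j,\Psi_j)$, where $\Psi_j$ is a rational function on a subvariety $Y_j$ of codimension $r$ and $\sum_j\operatorname{div}\Psi_j=0$. Its regulator is the linear form
\begin{equation}
\langle\reg\xi,\eta\rangle=\sum_{\sigma|\infty}\sum_j\int_{Y_{j,\sigma}}\log|\Psi_j|^2\,\eta_\sigma
\end{equation}
on the space of harmonic forms
\begin{equation}
\cH=\bigoplus_{\sigma|\infty}\cH_\sigma,\qquad \cH_\sigma=\{\eta\in H^{r,r}(X_\sigma)\mid F_\infty^*\eta=(-1)^r\eta\}.
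\end{equation}
This space is dual to the Deligne cohomology $H^{2r+1}_{\mathcal D}(X_{/\R},\R(m))\otimes\C$. Beilinson \cite{Bei} conjectured that the regulators of integral classes, together with the classes of algebraic cycles, form a rational structure on Deligne cohomology. Its covolume should be the leading term of $L(H^{2r}(X),s)$ at $s=r$.

The classical constructions use modular units, which do not exist on a compact $X$. For products of Shimura curves over $\Q$, Ramakrishnan \cite{Ra1} imported classes from modular curves, and in \cite{Ra2} he asked whether functions with CM divisors could be used instead. Garcia \cite{G1,G2} studied the currents $\log|\Psi|\delta_Y$ for $Y$ a special divisor and $\Psi$ one of the Borcherds products of \cite{Bru}. He evaluated related currents on theta lifts from $Sp_4$ and found near-central $L$-values, but did not obtain cycles with non-zero regulator. Ma \cite{Ma} arranged Borcherds products over $\Q$ into a complex mapping to the Gersten complex. He proposed using it to approach Beilinson's conjecture and a higher Chow version of Kudla's program.

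We call $\xi\in CH^m(X,1)\otimes\Qb$ a \emph{Borcherds cycle} if the $Y_j$ are components of special cycles and the divisors of the $\Psi_j$ are special. Our first theorem produces such cycles from coherent cohomology.

Let $G=Sp_{2m,F}$, and let $\overline S$ be a smooth projective toroidal compactification of the Hilbert--Siegel variety of neat level $K'\subset G(\A_f)$. Let $\cL$ be the line bundle of modular forms of parallel weight one. Both are defined over $\Qb$. Fix a place $\fq$ of odd residue characteristic such that $K=K_\fq K^\fq$, with $K_\fq$ the stabilizer of a self-dual lattice. Let $\cH^\fq\subset\cH$ be the sum of the Hecke eigenspaces at $\fq$ whose Satake parameter has neither $1$ nor $-1$ as an eigenvalue. For $\eta\in\cH^\fq$ and $\varphi\in\cS(V(\A_f)^m)$ fixed by $K\times K'$, a convergent theta integral defines a class
\[
\Theta(\eta,\varphi)\in H^1(\overline S,\cL^m);
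\]
see Section \ref{ss:theta}. For $r=1$ its kernel is the one used in \cite{G2}.

\begin{theorem}\label{thm:lift}
Suppose that $\varphi$ takes values in $\Qb$, and let $\alpha$ be a linear form on $H^1(\overline S,\cL^m)$ defined over $\Qb$. Then there is a Borcherds cycle $\xi(\alpha,\varphi)\in CH^m(X,1)\otimes\Qb$ such that
\[
\langle\reg\xi(\alpha,\varphi),\eta\rangle=\alpha(\Theta(\eta,\varphi))\qquad\text{for all }\eta\in\cH^\fq.
\]
\end{theorem}

Now let $\pi$ be an irreducible representation of $H(\A_f)$ whose $K$-invariants occur in $\cH$. Write $\cH_\pi=\mathcal A(\pi)\otimes\pi^K$ for the isotypic subspace, where $\mathcal A(\pi)=\bigoplus_\sigma\mathcal A_\sigma(\pi)$ is the multiplicity space.

\begin{hypotheses}\label{hyp}
\leavevmode
\begin{enumerate}
\item $\pi$ occurs in $H^i(X)$ only for $i=2r$.
\item Neither $1$ nor $-1$ is an eigenvalue of the Satake parameter of $\pi_\fq$.
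\item The partial standard $L$-function of $\pi$ does not vanish at $s=1$.
\end{enumerate}
\end{hypotheses}

We say that $\pi$ has \emph{generic parameter} if its Satake parameters agree almost everywhere with those of an isobaric sum of unitary cuspidal representations of general linear groups. In that case (1) follows from \cite{CZ} and (3) from the Jacquet--Shalika non-vanishing theorem. Hypothesis (2) is a Zariski open condition at a single place where $V$ is split.

Let $\Pi$ be a theta lift of $\pi$ to $G(\A_f)$, as in Definition \ref{def:Pi}. Let $\mathcal B(\Pi)$ be its multiplicity space in the interior part of $H^1(\overline S,\cL^m)$; this space has a natural $\Qb$-structure. Let $\mathcal R(\Pi)\subset\cH_\pi^\vee$ be the $\Qb$-span of the regulators of those $\xi(\alpha,\varphi)$ for which $\alpha$ kills the other isotypic summands of interior cohomology.

\begin{theorem}\label{thm:main}
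Assume Hypotheses \ref{hyp}.
\begin{enumerate}
\item[(a)] $\mathcal R(\Pi)$ spans $\cH_\pi^\vee$ over $\C$. In particular, the regulator on $CH^m(X,1)\otimes\C$ maps onto the $\pi$-part of Deligne cohomology.
\item[(b)] Suppose that $\pi$ has generic parameter and that $\mathcal A_\sigma(\pi)\neq0$ for every $\sigma$. Then $\Theta$ induces an isomorphism $\mathcal A(\pi)\cong\mathcal B(\Pi)$ of $d$-dimensional spaces, under which
\[
\mathcal R(\Pi)=\bigl(\mathcal B(\Pi)_{\Qb}\otimes\pi^K_{\Qb}\bigr)^\vee .
\]
In particular, $\mathcal R(\Pi)$ is a $\Qb$-structure on the $\pi$-part of Deligne cohomology.
\end{enumerate}
\end{theorem}

In (b), the integer $d$ is the order of vanishing at $s=0$ of the standard $L$-function of $\pi$, as Beilinson's conjecture requires. The adjoint motive of $\Pi$ should contain the standard motive of $\pi$. So (b) is also a form, in degree one, of the conjectures of Prasanna--Venkatesh, Horawa--Prasanna and Oh \cite{PV,HP,Oh} relating rational structures on automorphic cohomology to regulators.

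Two parts of Beilinson's conjecture for these classes are not proved here. We do not show that they are integral, and we do not identify their determinant with an $L$-value. Part (b) turns the second question into a period relation on $\overline S$.

For $r=1$ the theorem applies to products of Shimura curves over any totally real field. There the Borcherds cycles consist of functions with CM divisors on Hecke correspondences, as in Ramakrishnan's question.

\begin{theorem}\label{thm:curves}
Let $B$ be a quaternion division algebra over $F$, split at exactly one real place, and let $V=B$ with its reduced norm. Let $\pi_1,\pi_2$ be automorphic representations of $PB^\times$ of parallel weight $2$, without CM and not twists of each other. Then, for suitable $\fq$, both parts of Theorem \ref{thm:main} hold for every constituent $\pi$ of the restriction of $(\pi_1\boxtimes\pi_2)_f$ to $H(\A_f)$ with $\pi^K\neq0$.
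\end{theorem}

\subsection{Outline of the paper}
The generating series of special cycles of codimension $m$ has two kinds of symmetry. As a series of cycles it lies in the space $\cC$ of formal series invariant under the Siegel parabolic. As a series of divisor classes on cycles of codimension $r$, it lies in the space $\cJ$ of formal sums of Jacobi forms. This is the starting point of W.~Zhang's approach to Kudla's modularity conjecture \cite{Zh,YZZ}. The intersection $\cC\cap\cJ$ consists of modular forms; see \cite{BR,Po,Fan} for results of this type over $\Q$. We prove the version we need in Section \ref{ss:formal}, following Pollack's method.

Our idea is to use the quotient by $\cC+\cJ$. Its torsion embeds in $H^1(\overline S,\cL^m)$ (Section \ref{ss:coherent}), and linear forms on it give Borcherds cycles (Section \ref{ss:cycles}). Sections \ref{ss:green} and \ref{ss:theta} show that the regulator is a torsion element whose image is $\Theta$. They use the Green forms of Garcia and Sankaran \cite{GS}, and Proposition \ref{prop:green}(c) is close to a theorem of Sankaran \cite{San}. Section \ref{ss:nonvanishing} proves that $\Theta$ does not vanish, and Section \ref{ss:proofs} concludes. Theorem \ref{thm:curves} is proved in Section \ref{s:example}.

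\subsection{Notation}
\begin{itemize}
\item $\A$ is the ring of adeles of $F$, and $\V=V(\A_f)$. For a tuple $x$ of vectors, $T(x)=\frac12((x_i,x_j))$. We write $T\gg0$ for totally positive definite and $T\geq0$ for totally positive semidefinite.
\item For a real place $\sigma$, let $V_\sigma$ be the quadratic space over $F$ with finite part $\V$, of signature $(2r,2)$ at $\sigma$ and positive definite elsewhere. Let $H_\sigma=SO(V_\sigma)$, and let $\D_\sigma$ be its space of oriented negative planes.
\item $P$ is the Siegel parabolic of $G$, with elements $\mathbf n(b)\mathbf m(a)$. The Weil representation $\omega$ for the standard character $\psi$ satisfies
\[
\omega(\mathbf n(b)\mathbf m(a))\varphi(x)=\psi(\tr bT(x))\chi_V(\det a)|\det a|^m\varphi(xa).
\]
At real places $\chi_V=\mathrm{sgn}^m$.
\item $SL_2\subset G$ acts on the last hyperbolic plane. The standard parabolic $Q$ has Levi factor $GL_r\times SL_2$ and unipotent radical $U$, and $J=U\rtimes SL_2$. We write $x=(x',x_m)$, and $T'$ for the upper left $r\times r$ block of $T$.
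\item $\mathbb H$ is the product of $d$ Siegel half spaces of genus $m$, and $q^T=\exp(2\pi i\sum_\sigma\tr T_\sigma\tau_\sigma)$. In weight $k$, the group $G(F)$ acts on functions on $\mathbb H\times G(\A_f)/K'$ by $(f|\gamma)(\tau,g)=j(\gamma,\tau)^{-k}f(\gamma\tau,\gamma g)$. We also regard these as functions on $G(\A)$. The space of holomorphic invariants is $M_k$.
\item $dd^c=\frac{i}{2\pi}\partial\db$.
\end{itemize}

\section{Lifting coherent classes to higher Chow cycles}

\subsection{Special cycles and a Hecke operator}
For every $\sigma$ we have
\[
X_\sigma(\C)=H_\sigma(F)\backslash\D_\sigma\times H(\A_f)/K,
\]
and $F_\infty$ reverses the orientation of planes \cite[Ch.~II]{Mi}.

Call $x\in\V^j$, with $j\leq m$, \emph{admissible} if $T(x)\in Sym_j(F)$ and $T(x)\gg0$. Such an $x$ defines a special cycle $Z(x)\to X$ over $F$, the Shimura variety of its orthogonal complement \cite{Ku}. It depends only on the $K$-orbit of the $F$-span of $x$. For $T\gg0$ put
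\[
Z(T,\varphi)=\sum_{x\in K\backslash\V^j,\ T(x)=T}\varphi(x)Z(x).
\]
On $X_\sigma$ this cycle is uniformized by the subsets $\D_x\times\{h\}$ with multiplicities $\varphi(h^{-1}x)$, where $x\in V_\sigma^j$, $T(x)=T$ and $\D_x=\{z\perp x\}$ \cite[\S5.1]{GS}. The map $\varphi\mapsto Z(T,\varphi)$ commutes with Hecke operators.

If $V_\fq$ is not split then $\cH^\fq=0$, so we assume it is split. Let $\tq$ be the spherical Hecke operator at $\fq$ with Satake transform $s\mapsto\det(1-s^2)$ on $SO_{2m}(\C)$. It equals its transpose, and $\cH^\fq=\tq\cH$. Put
\[
\cS^0=\tq\cdot\cS(\V^m)^K .
\]
This space is stable under $G(\A_f)$.

\begin{lemma}\label{lem:t}
\leavevmode
\begin{enumerate}
\item[(a)] The operator $\tq$ annihilates $\cS(V_\fq^r)^{K_\fq}$.
\item[(b)] Functions in $\cS^0$ vanish on tuples that are linearly dependent over $F$.
\item[(c)] If $\eta\in\cH^\fq$ and $x\in\V^r$ is admissible, then the pullback of $\eta$ to $Z(x)$ is exact.
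\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the self-dual lattice at $\fq$. For $x\in V_\fq^r$, the reduction of $\Lambda\cap x^\perp$ has dimension at least $r+2$ and radical of dimension at most $r$. So $\Lambda\cap x^\perp$ contains a unimodular plane. Hence $x$ is fixed by a reflection of $\Lambda$, and the spinor norms of its stabilizer in $K_\fq$ include all units.

In particular, $K_\fq$-invariant functions on $V_\fq^r$ are $O(\Lambda)$-invariant. By Howe's theorem \cite[Ch.~5, I.4]{MVW}, applied with an unramified additive character, they are generated under $Sp_{2r}(F_\fq)$ by the characteristic function of $\Lambda^r$. On this function the Hecke algebra of $O(V_\fq)$ acts through restriction of Satake transforms to $SO_{2r+1}(\C)$ \cite{Ral}. That restriction kills $\det(1-s^2)$, which proves (a). Part (b) follows by restricting to the subspaces $\{x\mid xb=0\}\cong\V^r$, for $0\neq b\in F^m$.

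For (c), use strong approximation. The locally constant functions on $Z(x)_\sigma$ are spanned by the composites of the spinor norm with quadratic Hecke characters $\chi$. By the first paragraph, these $\chi$ are unramified at $\fq$. After shrinking $K^\fq$, each $\chi$ is a locally constant function on $X_\sigma$. Twisting by $\chi$ changes Satake parameters at $\fq$ by a sign, so $\chi\eta_\sigma$ lies in the image of $\tq$. By (a), its integral over $Z(x)_\sigma$ is zero. Thus the top degree form $\eta_\sigma$ has integral zero on every component.
\end{proof}

Since $V_\sigma$ is anisotropic, (b) has the following consequence. If $\varphi\in\cS^0$, $x\in V_\sigma^m$ and $\omega(g)\varphi(h^{-1}x)\neq0$, then both $T(x)$ and $T(x')$ are invertible.

\subsection{Formal Fourier series}\label{ss:formal}
We consider formal series $a=\sum_{T\geq0}a_T(g)q^T$ whose coefficients are functions on $G(\A_f)/K'$. The group $P(F)$ acts on them in each weight $k$. For $T'\in Sym_r(F)$, let $a_{T'}$ be the sum of the terms with upper left block $T'$.

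\begin{definition}
Let $\cF_k$ be the space of formal series of weight $k$ invariant under $(P\cap Q)(F)$. Let $\cC_k\subset\cF_k$ be the subspace of $P(F)$-invariants. Let $\cJ_k\subset\cF_k$ consist of those $a$ for which every $a_{T'}$ converges absolutely on $\mathbb H$ and is invariant under $SL_2(F)$.
\end{definition}

For fixed $g$, the coefficients of $a\in\cF_k$ are supported on a lattice. Hence $\cF$, $\cC$ and $\cJ$ are graded rings containing the ring of modular forms.

\begin{proposition}\label{prop:conv}
For $k>0$ we have $\cC_k\cap\cJ_k=M_k$.
\end{proposition}

\begin{proof}
Let $a\in\cC_k\cap\cJ_k$, and suppose first that only $T\gg0$ occur. Since $P(F)$ and $SL_2(F)$ generate $G(F)$, it suffices to prove polynomial growth of the coefficients. For $g\in\mathbf n(*)\mathbf m(c)G(\hat{\mathcal O}_F)$ put
\[
b(T,g)=|a_T(g)|\,N(\det T)^{-k/2},\qquad\Delta(T,g)=N(\det T)\,|\det c|_{\A_f}^{-2}.
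\]
Both take the same value at $(T,\mathbf n(*)\mathbf m(\gamma)g)$ and at $({}^t\gamma T\gamma,g)$, for $\gamma\in GL_m(F)$. Let $b^*(L)$ be the supremum of $b$ on the set $\Delta\leq L$.

Apply reduction theory for $GL_{m,F}$ to a pair with $b\neq0$ and $\Delta\leq L$. We may assume that $g$ lies in a fixed compact set, so that $T$ lies in a fixed lattice. We may also assume $T_\sigma={}^tu_\sigma\diag(t_{i,\sigma})u_\sigma$, with $u_\sigma$ upper unipotent and bounded, $t_{i,\sigma}\asymp t_i$ and $t_1\ll\dots\ll t_m$. Then $t_1\gg1$ and $\Delta\asymp(t_1\cdots t_m)^d$. Thus
\begin{equation}\label{eq:reduced}
\|T\|\ll L,\qquad N(\det T')\ll L^{1-1/m}.
\end{equation}
In particular $b^*(L)$ is finite.

Fix such a pair. Put $g_0=\mathbf m(\diag(T'^{-1/2},1))_\infty\,g$, and let $\mu$ be the supremum of $|a_{T'}|$ on $J(\A)g_0$. Let $S=\left(\begin{smallmatrix}T'&p\\{}^tp&*\end{smallmatrix}\right)\gg0$ and $g'\in J(\A_f)g$. Choose a real matrix $c$ with $\mathbf m(c)g'\in J(\A)g_0$ and ${}^tcSc=1$. Taking the $S$-th Fourier coefficient at this point gives
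\begin{equation}\label{eq:hecke}
b(S,g')\leq e^{2\pi md}\mu .
\end{equation}

Conversely, $\mu$ may be computed on a Siegel set of $J$. There $g'$ stays in a fixed compact set, the $SL_2$-coordinates satisfy $y_\sigma\gg1$, and the $U$-coordinates are bounded. The term of index $S$ has absolute value
\[
b(S,g')\prod_\sigma(t_\sigma y_\sigma)^{k/2}\exp\bigl(-2\pi r-2\pi y_\sigma(t_\sigma+T'_\sigma[w_\sigma+T_\sigma'^{-1}p_\sigma])\bigr).
\]
Here $t=\det S/\det T'$, the real vectors $w_\sigma$ are bounded, and $T'[w]={}^twT'w$. This is $O(b(S,g')e^{-c\,\ell(S)})$ for some $c>0$, where
\[
\ell(S)=\sum_\sigma\bigl(t_\sigma+T'_\sigma[w_\sigma+T_\sigma'^{-1}p_\sigma]\bigr).
\]
The absolute convergence of $a_{T'}$ now shows that $\mu<\infty$.

Counting lattice points and using \eqref{eq:reduced}, we get $\sum_Se^{-c\ell(S)/2}\ll L^A$ for a fixed $A$. If $\ell(S)\leq L^{1/(3md)}$ and $L$ is large, then $\Delta(S,g')\leq L^{1-1/(2m)}$. Using \eqref{eq:hecke} for the remaining terms, we obtain
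\[
\mu\ll L^A\Bigl(b^*\bigl(L^{1-1/(2m)}\bigr)+\mu\exp\bigl(-\tfrac c2L^{1/(3md)}\bigr)\Bigr).
\]
For large $L$ the last term can be absorbed on the left. By \eqref{eq:hecke} again, $b^*(L)\leq L^{A+1}b^*(L^{1-1/(2m)})$. Iteration gives $b^*(L)\ll L^{2m(A+1)}$.

For general $a$, we now know that $fa$ is modular for every cusp form $f$. The quotient $(fa)/f$ is independent of $f$. It is holomorphic, because cusp forms have no common zero on $\mathbb H$. Its Fourier expansion is $a$, because the formal series at a fixed $g$ form an integral domain.
\end{proof}

\subsection{From formal series to coherent cohomology}\label{ss:coherent}
The group $\Aut(\C/\Qb)$ acts on formal series through their coefficients. It preserves $\cF_k$ and $\cC_k$. It also preserves $M_k$ and $\cJ_k$: modular forms and Jacobi forms are spanned by those with algebraic coefficients, and rational points of the group preserve algebraicity \cite{Sh}.

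Choose $f_1,\dots,f_s\in M_l$, with $l\geq2$, having algebraic coefficients and no common zero on the Baily--Borel compactification. We may assume that the constant term of $f_1$ is non-zero for every $g$, so that $f_1$ is invertible in $\cC$. Put
\[
\cE=\{a\in\cF_m\mid f_ia\in\cC_{m+l}+\cJ_{m+l}\text{ for all }i\}\big/(\cC_m+\cJ_m).
\]
Given such an $a$, write $f_ia=c_i+j_i$ with $c_i\in\cC$ and $j_i\in\cJ$. Then $f_ic_k-f_kc_i=f_kj_i-f_ij_k$ is a modular form by Proposition \ref{prop:conv}. So
\begin{equation}\label{eq:cech}
(f_ic_k-f_kc_i)/(f_if_k)
\end{equation}
is a \v Cech cocycle of $\cL^m$ for the covering of $\overline S$ by the sets $f_i\neq0$. Each $c_i$ is unique up to a modular form. We therefore get a linear map
\[
\iota:\cE\to H^1(\overline S,\cL^m)
\]
that commutes with $\Aut(\C/\Qb)$.

\begin{lemma}\label{lem:inj}
The map $\iota$ is injective.
\end{lemma}

\begin{proof}
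Suppose that \eqref{eq:cech} is the coboundary of $(p_i/f_i^N)$, with $p_i$ modular and $N\geq1$. Put $c=f_1^{-N}(f_1^{N-1}c_1-p_1)\in\cC_m$. Then $f_i^Nc=f_i^{N-1}c_i-p_i$ for all $i$. So $u=a-c$ satisfies $f_i^Nu\in\cJ$ for all $i$.

We show that $u\in\cJ_m$. On a coset $SL_2(\A_f)g$ the indices $T'$ that occur lie in a lattice, so we may use induction on their total trace. By induction, the series $f_{i,0}^Nu_{T'}$ converge and are $SL_2(F)$-invariant, where $f_{i,0}$ is the coefficient of index $T'=0$. The $f_{i,0}$ are restrictions of the $f_i$ to a boundary component, so they have no common zero. The quotients $(f_{i,0}^Nu_{T'})/f_{i,0}^N$ thus glue to an invariant holomorphic function. Its Fourier expansion is $u_{T'}$, since $f_{1,0}$ has non-zero constant term.
\end{proof}

A \emph{relation} is a finite $\Qb$-linear combination $\beta$ of the functionals $a\mapsto a_T(g)$ that vanishes on $\cC_m+\cJ_m$.

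\begin{lemma}\label{lem:relation}
For every linear form $\alpha$ on $H^1(\overline S,\cL^m)$ defined over $\Qb$, there is a relation $\beta$ with $\beta=\alpha\circ\iota$ on $\cE$.
\end{lemma}

\begin{proof}
Give formal series the product topology, with $\C$ discrete. This makes them a linearly compact space in which $\cF_m$ and $\cC_m$ are closed. Inside $\cF_m$, the space $\cJ_m$ is cut out by the following conditions. For each $T'$, $g$ and $\gamma\in SL_2(F)$, the pair $(a_{T'}(\cdot,g),a_{T'}(\cdot,\gamma g))$ must consist of a Jacobi form for $J(F)\cap gK'g^{-1}$ and its translate. Such pairs form a finite-dimensional space, so $\cJ_m$ is closed.

A sum of two linearly compact subspaces is closed. Hence the finite $\C$-linear combinations of coefficients that vanish on $\cC_m+\cJ_m$ separate the points of $\cE$. They form a space stable under $\Aut(\C/\Qb)$, which is therefore spanned by relations. By Lemma \ref{lem:inj}, $\cE$ is finite-dimensional and its $\Aut(\C/\Qb)$-invariants form a $\Qb$-structure. Relations are rational for this structure and span $\cE^\vee$. So they give every $\Qb$-rational linear form on $\cE$.
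\end{proof}

\subsection{Borcherds cycles}\label{ss:cycles}
Let $Y$ be the disjoint union of the normalizations of the irreducible components of the special cycles of codimension $r$. Its components are smooth and projective, because $K$ is neat.

For admissible $x\in\V^m$, the cycle $Z(x)$ is a divisor on $Z(x')$, which we push forward to $Y$. Summing with weights $\varphi(x)$ gives a divisor $D(T,\varphi)$ on $Y$ whose image in $X$ is $Z(T,\varphi)$. We set both equal to zero unless $T\gg0$.

Let $\varphi\in\cS^0$ be fixed by $K'$, and consider
\begin{equation}\label{eq:series}
\sum_TZ(T,\omega(g)\varphi)q^T,\qquad\sum_TD(T,\omega(g)\varphi)q^T.
\end{equation}
The cycles depend only on the spans of $x$ and $x'$. So the first series is $P(F)$-invariant of weight $m$ as a series of cycles, and the second is $(P\cap Q)(F)$-invariant as a series of divisors.

\begin{lemma}\label{lem:YZZ}
Every linear form on $\operatorname{Pic}(Y)\otimes\C$ takes the second series in \eqref{eq:series} into $\cJ_m$.
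\end{lemma}

\begin{proof}
The coefficient of index $T'\gg0$ is a finite sum over $K$-orbits of tuples $x'$. Decompose $x_m$ along the span of $x'$ and its orthogonal complement. The contribution of $x'$ becomes a finite sum of products of two series. One is a Jacobi theta series of the definite space spanned by $x'$. The other is a generating series of special divisors on $Z(x')$, with constant term a multiple of the Hodge class. By Lemma \ref{lem:t}(b), these constant terms contribute zero in total. By \cite[Thm.~1.3]{YZZ}, the series of divisors is an automorphic form of weight $(r+2)/2$ with values in $\operatorname{Pic}(Z(x'))\otimes\C$. The lemma follows.
\end{proof}

Suppose that $\varphi$ is $\Qb$-valued and that $\beta$ is a relation. Applying $\beta$ to the second series gives a divisor on $Y$ with coefficients in $\Qb$. Since $\beta$ kills $\cJ_m$, it is the divisor of some $\Psi\in F(Y)^\times\otimes\Qb$. Since $\beta$ kills $\cC_m$, its image in $X$ is zero. Hence $\xi_\beta(\varphi)=(Y,\Psi)$ is a Borcherds cycle.

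Let $\eta\in\cH^\fq$. By Lemma \ref{lem:t}(c) we can write $\eta=dd^cu_\eta$ on $\coprod_\sigma Y_\sigma$, with $u_\eta$ smooth of type $(r-1,r-1)$. Define
\begin{equation}
\rho(\eta,\varphi)=\sum_T\Bigl(\sum_\sigma\int_{D(T,\omega(g)\varphi)_\sigma}u_\eta\Bigr)q^T\in\cF_m .
\end{equation}
The Poincar\'e--Lelong formula gives, for any choice of $\Psi$,
\begin{equation}\label{eq:regrho}
\langle\reg\xi_\beta(\varphi),\eta\rangle=\beta(\rho(\eta,\varphi)).
\end{equation}

\subsection{Green forms}\label{ss:green}
Fix $\sigma$. For a real vector $x$ and $z\in\D_\sigma$, put $R(x,z)=-(x_z,x_z)$, where $x_z$ is the projection of $x$ to $z$. This is the squared norm of a holomorphic section $s_x$ of the dual tautological bundle, and $s_x$ is linear in $x$. Let $\Omega$ be the Chern form of the tautological bundle, and put
\[
e(x)=e^{-2\pi R(x)},\qquad\kappa(x)=e(x)\bigl(i\,\nabla s_x\wedge\overline{\nabla s_x}-\Omega\bigr).
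\]
Multiplied by $e^{-2\pi T(x)}$, these are the Siegel Gaussian $\varphi^0$ and the Kudla--Millson form $\varphi_{KM}$. The latter is closed and has weight $m$ \cite{KM}. Direct differentiation gives
\begin{equation}\label{eq:trans}
t\partial_t\,\kappa(\sqrt t\,x)=-dd^ce(\sqrt t\,x).
\end{equation}

For a $j$-tuple $x$, put $R(x)=\sum R(x_i)$ and $\kappa(x)=\bigwedge\kappa(x_i)$, and define
\[
\nu_i(x)=e(x_i)\bigwedge_{k\neq i}\kappa(x_k),\qquad\mathfrak g(x)=\int_1^\infty\sum_i\nu_i(\sqrt t\,x)\,\frac{dt}t .
\]
Expanding the products shows that $\sum_i\nu_i(x)$ is $e^{-2\pi R(x)}$ times a polynomial in $\Omega$ and $\sum_i\nabla s_{x_i}\wedge\overline{\nabla s_{x_i}}$. Hence $\mathfrak g(xk)=\mathfrak g(x)$ for $k\in O(j)$.

Suppose that $T(x)$ is invertible, and let $\lambda$ be the least absolute value of its eigenvalues. If $T(x)$ is not positive, then $R(x)\geq2\lambda$. If it is positive, then
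\[
R(x,z)\geq\lambda R(xT(x)^{-1/2},z)\gg\lambda\operatorname{dist}(z,\D_x)^2,
\]
where $\D_x$ is totally geodesic of complex codimension $j$. In both cases, for compact $B\subset\D_\sigma$,
\begin{equation}\label{eq:gauss}
\int_Be^{-tR(x,z)}dz\ll_B(\lambda t)^{-j}\qquad(t>0).
\end{equation}
On $B$ we have $|\nabla s_x|\ll|x|$, and the quadratic form $2\tr T(x)+\frac32R(x)$ is uniformly positive definite. It follows that
\begin{equation}\label{eq:bound}
e^{-2\pi\tr T(x)}\int_B|\nu_i(\sqrt t\,x)|\ll_Bt^{-1}\lambda^{-j}e^{-c|x|^2}\qquad(t\geq1).
\end{equation}
Finally, $\kappa(\sqrt t\,x)$ tends to the current $\delta_{\D_x}$ as $t\to\infty$. This is a Gaussian integral in local coordinates that include the $s_{x_i}$.

Now fix $\eta\in\cH^\fq$ and $\varphi\in\cS^0$. For a form $\zeta(x)$ depending equivariantly on an $m$-tuple, and $a\in GL_m(\R)$, write
\[
\langle\zeta\rangle_{\sigma,T}(a)=\int_{X_\sigma}\ \sum_{x\in V_\sigma^m,\ T(x)=T}\omega(g)\varphi(h^{-1}x)\,\zeta(xa)\wedge\eta_\sigma .
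\]
With $\operatorname{Im}\tau_\sigma=a_\sigma{}^ta_\sigma$, define
\begin{equation}
\cG(\tau,g)=\sum_\sigma\sum_{T\in Sym_m(F)}\langle\mathfrak g\rangle_{\sigma,T}(a_\sigma)\,q^T .
\end{equation}

\begin{proposition}\label{prop:green}
\leavevmode
\begin{enumerate}
\item[(a)] The series $\cG$ converges absolutely and locally uniformly. It is $P(F)$-invariant of weight $m$.
\item[(b)] Put $a_t=a\diag(\sqrt{t_1},\dots,\sqrt{t_m})$. Then $t_i\partial_{t_i}\langle\mathfrak g\rangle_{\sigma,T}(a_t)=-\langle\nu_i\rangle_{\sigma,T}(a_t)$.
\item[(c)] For every $T'$, the series $\rho(\eta,\varphi)_{T'}$ converges absolutely, and $\cG_{T'}+\rho(\eta,\varphi)_{T'}$ is invariant under $SL_2(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The tuples $x$ that contribute lie in a lattice and have invertible $T(x)$. So $|N(\det T(x))|$ is bounded below, and $\lambda^{-1}$ is bounded by a polynomial in the size of $x$ at all real places. Convergence follows from \eqref{eq:bound}. Invariance follows from the formulas for $\omega$.

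(b) Write $E_i=\langle\nu_i\rangle_{\sigma,T}(a_t)$ and $\partial_i=t_i\partial_{t_i}$. For functions $e_1,e_2$, the form $e_1dd^ce_2-e_2dd^ce_1$ lies in $\operatorname{im}\partial+\operatorname{im}\db$. So \eqref{eq:trans} and Stokes' theorem give
\begin{equation}\label{eq:closed}
\partial_iE_k=\partial_kE_i .
\end{equation}
Consequently
\[
\partial_i\int_1^L\sum_kE_k(st)\,\frac{ds}s=E_i(Lt)-E_i(t).
\]
By \eqref{eq:bound}, $E_i(Lt)\to0$ locally uniformly as $L\to\infty$.

(c) Take $a$ block upper triangular with upper left block $a'$. Then $xa=(x'a',y)$ for a vector $y$. The matrix $a'\,{}^ta'$ is a function of $\tau$ that is invariant under $J(\R)$. Put
\[
E(s,t)=\sum_{i\leq r}E_i(s,\dots,s,t),\qquad E'(s,t)=E_m(s,\dots,s,t).
\]
By \eqref{eq:closed}, the form $E\,ds/s+E'\,dt/t$ is closed. Integrating it around the triangle with vertices $(1,1)$, $(L,1)$ and $(L,L)$ gives
\begin{equation}\label{eq:triangle}
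\langle\mathfrak g\rangle_{\sigma,T}(a)=\int_1^\infty E(s,1)\frac{ds}s+\lim_{L\to\infty}\int_1^LE'(L,t)\frac{dt}t .
\end{equation}

We claim that $E'(L,t)=O(1/t)$ for $1\leq t\leq L$. In this range
\[
e^{-2\pi LR(x'a')-2\pi tR(y)}\leq e^{-\pi LR(x'a')}e^{-\pi tR(xa)}.
\]
For fixed $T$ we have $R(xa)\geq c|x|^2-C$ on compact sets. So, by \eqref{eq:gauss} with $j=r$, everything outside small neighbourhoods of finitely many $\D_x$ contributes $O(e^{-ct})$, uniformly in $L$. Near $\D_x$ the sections attached to the columns of $xa$ are part of a coordinate system. The contribution there is $O(L^r\cdot L^{-r}t^{-1})$, which proves the claim.

We may therefore pass to the limit under the last integral in \eqref{eq:triangle}. Since $\kappa(\sqrt L\,x'a')\to\delta_{\D_{x'}}$, the limit $E'(\infty,t)$ is a weighted sum of integrals of $e(\sqrt t\,y)\eta_\sigma$ over the cycles $Z(x')_\sigma$. This sum is empty unless $T'\gg0$. On these cycles $\eta=dd^cu_\eta$. By Stokes' theorem and \eqref{eq:trans}, the integrand may be replaced by $-t\partial_t\,\kappa(\sqrt t\,y)\wedge u_\eta$. The boundary term at $t=\infty$ is the integral of $u_\eta$ over $D(T,\omega(g)\varphi)_\sigma$.

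Summing over $\sigma$ and over all $T$ with block $T'$, we obtain
\begin{equation}\label{eq:jacobi}
\cG_{T'}+\rho(\eta,\varphi)_{T'}=\sum_\sigma\int_{X_\sigma}\sum_{\substack{x'\in V_\sigma^r\\T(x')=T'}}\mathfrak g(x'a')\wedge\vartheta_{x'}\wedge\eta_\sigma+\sum_\sigma\sum_{x'}\int_{Z(x')_\sigma}\vartheta_{x'}\wedge u_\eta .
\end{equation}
The last sum is over $K$-orbits of admissible tuples with moment $T'$. In the uniformization of $X_\sigma$,
\[
\vartheta_{x'}(\tau,g)=\sum_{x_m\in V_\sigma}\omega(g)\varphi(h^{-1}x)\,\kappa(y)\,q^{T(x)} .
\]
The right side of \eqref{eq:jacobi} converges absolutely, by \eqref{eq:bound} with $j=r$. Hence so does $\rho(\eta,\varphi)_{T'}$.

Up to the $J(\R)$-invariant factor $e^{-2\pi R(x'a')}$, the series $\vartheta_{x'}$ is the restriction to $Q(\R)G(\A_f)$ of a partial theta series $\sum_{x_m}\omega(\cdot)\Phi(x',x_m)$. Here $\Phi_\infty$ is Gaussian, except for $\varphi_{KM}$ in the last variable at $\sigma$. It has weight $m$ for $SL_2$ at every real place. By Poisson summation in $x_m$, the series $\vartheta_{x'}$ is $SL_2(F)$-invariant.
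\end{proof}

\subsection{Theta lifts valued in coherent cohomology}\label{ss:theta}
Let $\tilde\varphi_\sigma$ be the archimedean Schwartz form that is Gaussian at the places other than $\sigma$, and equals
\[
\varphi_{KM}(x_1)\wedge\dots\wedge\varphi_{KM}(x_r)\,\varphi^0(x_m)
\]
at $\sigma$. For $g\in G(\A)$ define
\begin{equation}
\theta_\sigma(\eta,\varphi)(g)=\int_{X_\sigma}\sum_{x\in V_\sigma^m}\omega(g,h)(\varphi\otimes\tilde\varphi_\sigma)(x)\wedge\eta_\sigma .
\end{equation}

Let $\partial S$ be the boundary divisor of $\overline S$. We use the following results of Harris \cite{H1,H2}.
\begin{itemize}
\item The Dolbeault complexes of rapidly decreasing and of slowly increasing forms resolve $\cL^k(-\partial S)$ and $\cL^k$, respectively.
\item Harmonic cusp forms inject into interior cohomology, which is the image of $H^1(\overline S,\cL^k(-\partial S))$ in $H^1(\overline S,\cL^k)$.
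\item Interior cohomology is a subquotient of the space of square-integrable harmonic forms.
\end{itemize}
A cuspidal form is harmonic exactly when the Casimir element acts on it as it does on $M_k$.

\begin{proposition}\label{prop:theta}
Let $\eta\in\cH^\fq$ and $\varphi\in\cS^0$, and put $\Theta(\eta,\varphi)=\db\cG$.
\begin{enumerate}
\item[(a)] $\Theta(\eta,\varphi)$ is a harmonic cuspidal $(0,1)$-form with values in $\cL^m$. Its value on the lowering operator $L_\sigma$ of $SL_2$ at $\sigma$ is $-\theta_\sigma(\eta,\varphi)$.
\item[(b)] The series $\rho(\eta,\varphi)$ defines an element of $\cE$, and $\iota(\rho(\eta,\varphi))$ is the class of $\Theta(\eta,\varphi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Proposition \ref{prop:green}(b), we have $L_\sigma\cG=-\theta_\sigma(\eta,\varphi)$ on $P(\R)G(\A_f)$. The $O(m)$-conjugates of $L_\sigma$ span the antiholomorphic tangent space at $\sigma$. So $\Theta$ is smooth, and hence $\cG$ is smooth. The form $\Theta$ is $P(F)$-invariant. It is also $SL_2(F)$-invariant, by Proposition \ref{prop:green}(c), because $\rho_{T'}$ is holomorphic. Thus it is $G(F)$-invariant. Since $G(F)P(\R)$ is dense in $G(\R)$, the formula for its value on $L_\sigma$ holds on all of $G(\A)$.

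The constant term of $\theta_\sigma$ along a standard maximal parabolic involves only tuples with $T(x_1)=0$, that is, with $x_1=0$. It vanishes by Lemma \ref{lem:t}(b).

In the Weil representation, the suitably normalized Casimir elements of the two groups differ by a constant that does not depend on the signature. The Casimir element kills $\eta$. It also kills the trivial representation of $O(2m)$, whose lift is holomorphic of weight $m$. So $\Theta$ is harmonic.

(b) The canonical bundle of $\overline S$ is $\cL^{m+1}(-\partial S)$, and $\cL$ is nef and big. By Kawamata--Viehweg vanishing, $H^1(\overline S,\cL^{m+l}(-\partial S))=0$. So $f_i\Theta=\db\,\Xi_i$, with $\Xi_i$ rapidly decreasing and $G(F)$-invariant.

The function $c_i=\Xi_i-f_i\cG$ is holomorphic and $P(F)$-invariant. Koecher's argument uses only this invariance, so $c_i\in\cC_{m+l}$. Moreover
\[
f_i\rho-c_i=f_i(\rho+\cG)-\Xi_i
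\]
lies in $\cJ_{m+l}$, by Proposition \ref{prop:green}(c) applied index by index. Thus $\rho\in\cE$. The cocycle \eqref{eq:cech} equals $\Xi_k/f_k-\Xi_i/f_i$, and $\db(\Xi_i/f_i)=\Theta$. With the corresponding sign convention for the Dolbeault isomorphism, it represents $\Theta$.
\end{proof}

Choose a polynomial $\mathsf e$ in $\tq$, with algebraic coefficients and no constant term, that acts as the identity on $\cH^\fq$. For arbitrary $\varphi\in\cS(\V^m)^K$ we have $\theta_\sigma(\eta,\varphi)=\theta_\sigma(\eta,\mathsf e\varphi)$. We put $\Theta(\eta,\varphi)=\Theta(\eta,\mathsf e\varphi)$, so that (a) remains true.

\subsection{Non-vanishing of the theta lift}\label{ss:nonvanishing}
\begin{definition}\label{def:Pi}
For each finite $v$, choose an irreducible representation $\tau_v$ of $O(V_v)$ that contains $\pi_v$ and has non-zero theta lift to $G(F_v)$. Take $\tau_v$ spherical for almost all $v$. We call $\Pi=\otimes_v\theta(\tau_v)$ a \emph{theta lift} of $\pi$.
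\end{definition}

Such $\tau_v$ exist, because the first occurrence indices of $\tau_v$ and $\tau_v\otimes\det$ add up to $2m$ \cite{SZ}. By Howe duality \cite{GT}, $\Pi$ is irreducible. Moreover there is a non-zero $H(\A_f)$-invariant and $G(\A_f)$-equivariant map
\begin{equation}\label{eq:p}
p:\pi\otimes\cS(\V^m)\to\Pi,
\end{equation}
unique up to a scalar.

Fix $\sigma$. Let $\epsilon\in O(V_\sigma)(F)$ be the reflection in a vector that is positive at $\sigma$, and choose a base point of $\D_\sigma$ orthogonal to that vector. Then $\epsilon$ lies in the maximal compact subgroup
\[
K_\infty=O(2r)\times O(2)\times O(2m)^{d-1}.
\]
Let $W$ be the representation of $O(2r)$ of highest weight $(2,\dots,2)$, viewed as a representation of $K_\infty$. It is irreducible under $K_\infty\cap H_\sigma(\R)$. Under $SO(2r)$ it has two constituents, each of which occurs once in
\[
\textstyle\bigwedge^{r,r}\mathfrak p\cong\bigwedge^r\C^{2r}\otimes\bigwedge^r\C^{2r}.
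\]

By \cite{VZ}, only one irreducible unitary representation of $H_\sigma(\R)$ has cohomology of type $(r,r)$ and none outside degree $2r$. It is the discrete series $\delta$ with Harish-Chandra parameter $(r,\dots,1;0)$, trivial on the compact factors. It contains $W$ once. Its harmonic forms make up the plane $\Hom_{K_\infty^0}(W,\delta)$, on which $F_\infty$ has both eigenvalues.

Let $\delta^+$ be the extension of $\delta$ to $O(V_\sigma)(\R)$ that contains $W$. At $\sigma$, it is the theta lift of the holomorphic discrete series of $Sp_{2r}(\R)$ of weight $r+1$ \cite{Li,Paul}. By persistence, $\delta^+$ has non-zero lift to $G(\R)$.

\begin{proposition}\label{prop:nonzero}
Assume Hypotheses \ref{hyp}, and let $0\neq a\in\mathcal A_\sigma(\pi)$. Then $\theta_\sigma(a\otimes v,\varphi)$ has non-zero $\Pi$-isotypic component for some $v\in\pi^K$ and some $\varphi$.
\end{proposition}

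\begin{proof}
By (1), $a$ generates an irreducible automorphic representation $\tilde\pi\cong\delta\otimes\pi$ of $H_\sigma$. Let $f\in\tilde\pi$, and let $\Phi$ be a Schwartz function whose archimedean part lies in the Fock model. Let $I(f,\Phi)$ be the $\Pi$-isotypic cuspidal component of
\[
\int_{H_\sigma(F)\backslash H_\sigma(\A)}\theta(g,h;\Phi)f(h)\,dh .
\]
Suppose that the proposition fails. We first show that
\begin{equation}\label{eq:vanish}
I(f,\Phi)=0\quad\text{whenever $\Phi$ has $K_\infty$-type $W$.}
\end{equation}

In the Fock model \cite{KM}, the form $\tilde\varphi_\sigma$ is a non-zero multiple of
\[
(z_1\wedge\dots\wedge z_r)\otimes(z_1\wedge\dots\wedge z_r),
\]
where $z_i\in\C^{2r}$ collects the positive variables of $x_i$. Evaluating on a basis of a maximal isotropic subspace shows that its $W$-component is non-zero. The coefficients $\Phi_i$ of this component span a copy of $W$ in degree $2r$.

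The forms $\tilde\varphi_\sigma$ and $a\otimes v$ lie in the same eigenspace of $F_\infty$. So their wedge product is a non-zero multiple of $\sum_i\Phi_if_i$, where the $f_i$ form the dual basis of $W\otimes v\subset\tilde\pi$. As $W$ occurs once in $\delta$ and $\pi^K$ generates $\pi$, we conclude that $I$ vanishes on $\tilde\pi\times(\Phi_i\otimes\cS(\V^m))$.

By \cite[\S3]{Howe}, the $W$-isotypic part of the Fock space is generated under the Lie algebra of $G(\R)$ by its part of least degree, namely $2r$. That part is irreducible under $K_\infty\times U(m)^d$, because $O(2)$ acts trivially on $W$. This proves \eqref{eq:vanish}. The same vanishing holds for the conjugate $\tilde\pi^\epsilon$, since $\epsilon\in K_\infty$.

Consider the automorphic forms on $O(V_\sigma)$ all of whose right translates by $K_\infty O(\V)$ restrict to elements of $\tilde\pi+\tilde\pi^\epsilon$. They form a non-zero representation $\mathcal I$; to see this, apply the orthogonal projection onto $\tilde\pi+\tilde\pi^\epsilon$ on each coset of $H_\sigma(\A)$. The space $\mathcal I$ is stable under twisting by $\det$ at any even number of places. An irreducible subrepresentation of $\mathcal I$ differs from $\delta^+\otimes\bigotimes_v\tau_v$ by twists by $\det$ at finitely many places. By (2), $\pi_\fq$ is not isomorphic to its outer conjugate, so $\tau_\fq\cong\tau_\fq\otimes\det$. Hence $\mathcal I$ contains a representation
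\[
\tau\cong\delta^+\otimes\bigotimes_v\tau_v .
\]

By Lemma \ref{lem:t}(a) and (2), the lifts of $\tau$ to $Sp_{2j}$ vanish for $j\leq r$. All its local lifts to $G$ are non-zero. In this situation \cite[Thms.~1.2(ii) and 1.3(ii)]{GQT} state that the complete standard $L$-function of $\tau$ is holomorphic at $s=1$, and that the global lift to $G$ is non-zero if $L(1,\tau)\neq0$. The latter holds by (3), since local factors have no zeros.

The global lift is cuspidal with finite part $\Pi$. As $\tau$ is irreducible, the lift is non-zero on some pair $(f,\Phi)$ of $K_\infty$-type $W$. But an integral over the automorphic quotient of $O(V_\sigma)$ is an average of integrals over that of $H_\sigma$, applied to translates by $K_\infty O(\V)$. This contradicts \eqref{eq:vanish}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:lift} and \ref{thm:main}}\label{ss:proofs}
Given $\alpha$, choose a relation $\beta$ as in Lemma \ref{lem:relation}, and put $\xi(\alpha,\varphi)=\xi_\beta(\mathsf e\varphi)$. By \eqref{eq:regrho} and Proposition \ref{prop:theta}(b),
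\[
\langle\reg\xi(\alpha,\varphi),\eta\rangle=\beta(\rho(\eta,\mathsf e\varphi))=\alpha(\iota(\rho(\eta,\mathsf e\varphi)))=\alpha(\Theta(\eta,\varphi)).
\]
This proves Theorem \ref{thm:lift}.

Now assume Hypotheses \ref{hyp}, so that $\cH_\pi\subset\cH^\fq$. In the limit over $K'$, interior cohomology is a semisimple admissible representation of $G(\A_f)$ defined over $\Qb$. By Proposition \ref{prop:nonzero} it contains $\Pi$. So $\Pi$ and the summand $\mathcal B(\Pi)\otimes\Pi$ are defined over $\Qb$. The same is true of $\pi$, and of the map $p$ in \eqref{eq:p} after scaling.

By the uniqueness of $p$, there is a linear map $b:\mathcal A(\pi)\to\mathcal B(\Pi)$ such that the $\Pi$-component of $\Theta(a\otimes v,\varphi)$ is $b(a)\otimes p(v\otimes\varphi)$. Harmonic cusp forms inject into cohomology, and the value of $\Theta$ on $L_\sigma$ involves only $\mathcal A_\sigma(\pi)$. So Proposition \ref{prop:nonzero} shows that $b$ is injective. For the linear forms $\alpha$ in the definition of $\mathcal R(\Pi)$, Theorem \ref{thm:lift} reads
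\[
\langle\reg\xi(\alpha,\varphi),a\otimes v\rangle=\alpha\bigl(b(a)\otimes p(v\otimes\varphi)\bigr).
\]
Since $\pi$ is irreducible, $p(v\otimes\cdot)\neq0$ for $v\neq0$. Letting $\alpha$, $\varphi$ and $K'$ vary, we find
\begin{equation}\label{eq:image}
\mathcal R(\Pi)=b^*\bigl(\mathcal B(\Pi)^\vee_{\Qb}\bigr)\otimes(\pi^K_{\Qb})^\vee .
\end{equation}
Part (a) of Theorem \ref{thm:main} follows from the injectivity of $b$.

In (b) we have $\dim\mathcal A(\pi)\geq d$ by assumption. In view of \eqref{eq:image}, it remains to show that $\dim\mathcal B(\Pi)\leq d$. Let $\Sigma$ be the isobaric sum attached to $\pi$. Let $\Pi_\infty\otimes\Pi$ occur in the discrete spectrum of $G$ and contribute harmonic forms with values in $\cL^m$.

By the unramified theta correspondence and the Jacquet--Shalika classification theorem, its Arthur parameter is the generic parameter $(\Sigma\boxplus1)\otimes\chi_V$. By \cite[Thm.~1.5.2]{Ar} and \cite{Moe}, it occurs with multiplicity one, and each real component lies in the packet of the local parameter. That parameter belongs to a generic unitary representation of $GL_{2m+1}(\R)$ with integral infinitesimal character. Its exponents lie in $\frac12\mathbb Z\cap(-\frac12,\frac12)$, so they vanish. Thus $\Pi_\infty$ is tempered.

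By the theorems of Schmid, Williams and Mirkovi\'c \cite[Thms.~3.4 and 3.5]{H2}, exactly two tempered representations of $Sp_{2m}(\R)$ have $\db$-cohomology in weight $m$. They are the two limits of discrete series with parameter $(m-1,\dots,1,0)$. Their cohomology is one-dimensional, in degrees $0$ and $1$ respectively. By the K\"unneth formula, exactly $d$ tempered representations $\Pi_\infty$ have cohomology in degree one, and each contributes one dimension. Hence $\dim\mathcal B(\Pi)\leq d$. \qed

\section{An example: Products of Shimura curves over totally real fields}\label{s:example}
Let $B$, $V$, $\pi_1$, $\pi_2$ and $\pi$ be as in Theorem \ref{thm:curves}. Then $GSO(V)=(B^\times\times B^\times)/\mathbb G_m$, and $X$ is finite over a union of components of a product of two Shimura curves. The special curves map to Hecke correspondences, and the special divisors on them consist of CM points.

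\subsection{Proof of Theorem \ref{thm:curves}}
A representation that contributes outside degree $2$ is trivial on one of the two factors $SL_2(\R)$ at the split place. By strong approximation, it is trivial on the corresponding group of norm one elements of $B(\A_f)$. This is not true of $\pi$, so (1) holds.

The Satake parameter at an unramified place has eigenvalues $\alpha_1^{\pm1}\alpha_2^{\pm1}$, where $\alpha_i^{\pm1}$ are the parameters of $\pi_i$. If one of these eigenvalues were $\pm1$ at almost every place, then $\pi_1$ and $\pi_2$ would have the same adjoint lift. By \cite{Ra3} they would be twists of each other. So (2) holds for infinitely many $\fq$.

Again by \cite{Ra3}, the product $\pi_1\boxtimes\pi_2$ transfers to a cuspidal representation of $GL_4$. So $\pi$ has generic parameter and (3) holds.

Finally, $V_\sigma$ is the quaternion algebra that has the same finite ramification as $B$ and is split at $\sigma$. The Jacquet--Langlands transfer of $\pi_1\boxtimes\pi_2$ to $GSO(V_\sigma)$ has no non-trivial self-twist. Hence every constituent of its restriction to $H_\sigma(\A)$ is automorphic \cite[Ch.~4]{HS}. One such constituent is $\delta\otimes\pi$, so $\mathcal A_\sigma(\pi)\neq0$. \qed

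\subsection{The regulator matrix}
Here $\Pi$ is a constituent of the finite part of a Yoshida lift of $(\pi_1,\pi_2)$. Choose $0\neq a_\sigma\in\mathcal A_\sigma(\pi)$ for each $\sigma$, a vector $0\neq v\in\pi^K_{\Qb}$, and a basis $\alpha_1,\dots,\alpha_d$ of $\mathcal B(\Pi)_{\Qb}^\vee$. By \eqref{eq:image}, there are Borcherds cycles $\xi_1,\dots,\xi_d\in CH^2(X,1)\otimes\Qb$ with
\[
\bigl(\langle\reg\xi_i,a_\sigma\otimes v\rangle\bigr)_{i,\sigma}=\bigl(\alpha_i(b(a_\sigma))\bigr)_{i,\sigma}\in GL_d(\C).
\]
The right side is the period matrix of the Yoshida lift in $H^1(\overline S,\cL^2)$. Any $d$ elements of $\mathcal R(\Pi)$ give an algebraic multiple of its determinant. The determinant that Beilinson's conjecture compares with $L^{(d)}(\pi_1\times\pi_2,0)$ thus has a non-zero candidate, built from CM points and well defined up to $\Qb^\times$ once $\Pi$ and the $a_\sigma$ are fixed.

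\begin{thebibliography}{99}
\small
\bibitem{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{Bei} A. Beilinson, Higher regulators and values of $L$-functions, \emph{J. Soviet Math.} 30 (1985).
\bibitem{Bru} J. H. Bruinier, Regularized theta lifts for orthogonal groups over totally real fields, \emph{J. Reine Angew. Math.} 672 (2012).
\bibitem{BR} J. H. Bruinier and M. Westerholt-Raum, Kudla's modularity conjecture and formal Fourier--Jacobi series, \emph{Forum Math. Pi} 3 (2015).
\bibitem{CZ} R. Chen and J. Zou, Arthur's multiplicity formula for even orthogonal groups and unitary groups, arXiv preprint, 2021.
\bibitem{Fan} H. Fan, On the cohomological dimension of Siegel modular varieties and the modularity of formal Siegel modular forms, arXiv:2511.00799.
\bibitem{GQT} W. T. Gan, Y. Qiu and S. Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).
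\bibitem{GT} W. T. Gan and S. Takeda, A proof of the Howe duality conjecture, \emph{J. Amer. Math. Soc.} 29 (2016).
\bibitem{G1} L. E. Garcia, Regularized theta lifts and $(1,1)$-currents on GSpin Shimura varieties. I, arXiv:1409.7353.
\bibitem{G2} L. E. Garcia, On the values of some singular currents on Shimura varieties of orthogonal type, arXiv preprint, 2014.
\bibitem{GS} L. E. Garcia and S. Sankaran, Green forms and the arithmetic Siegel--Weil formula, \emph{Invent. Math.} 215 (2019).
\bibitem{H1} M. Harris, Automorphic forms of $\db$-cohomology type as coherent cohomology classes, \emph{J. Differential Geom.} 32 (1990).
\bibitem{H2} M. Harris, Automorphic forms and the cohomology of vector bundles on Shimura varieties, in \emph{Automorphic forms, Shimura varieties, and $L$-functions} II, Academic Press, 1990.
\bibitem{HS} K. Hiraga and H. Saito, On $L$-packets for inner forms of $SL_n$, \emph{Mem. Amer. Math. Soc.} 215 (2012).
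\bibitem{HP} A. Horawa and K. Prasanna, Motivic action for Siegel modular forms, arXiv:2307.04115.
\bibitem{Howe} R. Howe, Transcending classical invariant theory, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{Ku} S. Kudla, Algebraic cycles on Shimura varieties of orthogonal type, \emph{Duke Math. J.} 86 (1997).
\bibitem{KM} S. Kudla and J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, \emph{Publ. Math. IH\'ES} 71 (1990).
\bibitem{Li} J.-S. Li, Theta lifting for unitary representations with nonzero cohomology, \emph{Duke Math. J.} 61 (1990).
\bibitem{Ma} S. Ma, Borcherds products approximating Gersten complex, arXiv:2601.13643.
\bibitem{Mi} J. S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in \emph{Automorphic forms, Shimura varieties, and $L$-functions} I, Academic Press, 1990.
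\bibitem{Moe} C. M{\oe}glin, Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques, \emph{Clay Math. Proc.} 13 (2011).
\bibitem{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem{Oh} G. Oh, Coherent cohomology of Shimura varieties, motivic cohomology, and archimedean $L$-packets, arXiv:2211.17233.
\bibitem{Paul} A. Paul, On the Howe correspondence for symplectic-orthogonal groups, \emph{J. Funct. Anal.} 228 (2005).
\bibitem{Po} A. Pollack, Automatic convergence for Siegel modular forms, arXiv:2408.16392; Automatic convergence for holomorphic modular forms, arXiv:2603.00838.
\bibitem{PV} K. Prasanna and A. Venkatesh, Automorphic cohomology, motivic cohomology, and the adjoint $L$-function, \emph{Ast\'erisque} 428 (2021).
\bibitem{Ral} S. Rallis, Langlands' functoriality and the Weil representation, \emph{Amer. J. Math.} 104 (1982).
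\bibitem{Ra1} D. Ramakrishnan, Higher regulators on quaternionic Shimura curves and values of $L$-functions, \emph{Contemp. Math.} 55 (1986).
\bibitem{Ra2} D. Ramakrishnan, Problems arising from the Tate and Beilinson conjectures in the context of Shimura varieties, in \emph{Automorphic forms, Shimura varieties, and $L$-functions} II, Academic Press, 1990.
\bibitem{Ra3} D. Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$, \emph{Ann. of Math.} 152 (2000).
\bibitem{San} S. Sankaran, Arithmetic special cycles and Jacobi forms, arXiv:2002.03499.
\bibitem{Sh} G. Shimura, On certain reciprocity-laws for theta functions and modular forms, \emph{Acta Math.} 141 (1978).
\bibitem{SZ} B. Sun and C.-B. Zhu, Conservation relations for local theta correspondence, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{VZ} D. Vogan and G. Zuckerman, Unitary representations with non-zero cohomology, \emph{Compositio Math.} 53 (1984).
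\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, The Gross--Kohnen--Zagier theorem over totally real fields, \emph{Compos. Math.} 145 (2009).
\bibitem{Zh} W. Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.
\end{thebibliography}

\end{document}
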